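\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmgen}{Theorem \ref{general}}
\newtheorem*{thmtwo}{Theorem \ref{two}}

\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cl}{\overline}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\capa}{cap}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title{Hyperbolic groups of minimal conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Gromov hyperbolic group whose boundary is a topological $n$-sphere, $n\geq 2$, has conformal dimension $n$ only if it acts geometrically on $\Hy^{n+1}$. Bonk and Kleiner proved this when the infimum defining the conformal dimension is attained; we make no such assumption. The sphere may be replaced by any connected $n$-dimensional boundary that is not locally separated by sets of dimension at most $n-2$. As a consequence, the conformal dimensions of Gromov--Thurston manifolds accumulate at $n$ strictly from above. For the $2$-sphere, planar topology can replace the hypothesis on conformal dimension, and the argument gives a proof of Cannon's conjecture.
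\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Szpilrajn says that a compact metric space $Z$ of topological dimension at least $n$ satisfies
$$\mathcal{H}_n(Z)>0,$$
where $\mathcal{H}_n$ is Hausdorff measure. On doubling, linearly locally contractible $n$-manifolds this becomes quantitative. Kinneberg \cite{Kin1} showed that separating sets and balls in such a manifold are, up to a constant, at least as large as they would be in $\R^n$. His hypotheses survive any quasisymmetric change of metric, and they hold whenever the boundary of a hyperbolic group is a sphere.

For boundaries of groups, the main interest of such lower bounds lies in the case of equality. Bonk and Kleiner \cite{BK1} proved that if a boundary of topological dimension $n\geq 2$ is quasisymmetric to an Ahlfors $n$-regular space, then the group acts geometrically on real hyperbolic space $\Hy^{n+1}$. The natural invariant of the group, however, is its conformal dimension, the \emph{infimum} of the dimensions of all Ahlfors regular metrics quasisymmetric to a visual one. This infimum is often not attained, and a minimizing sequence of metrics comes with no control on distortion. Does the numerical equality of conformal and topological dimension already force hyperbolic geometry?

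We show that it does.

\begin{theorem}\label{main}
Let $G$ be a hyperbolic group whose boundary is homeomorphic to $\Sp^n$, $n\geq 2$. Then $\Cdim(\partial G)\geq n$, with equality if and only if $G$ acts geometrically on $\Hy^{n+1}$.
\end{theorem}

Thus a single quasi-isometry invariant number decides whether a closed negatively curved manifold of dimension at least three has the homotopy type of a hyperbolic one.

\subsection{Definitions and results}

We write $B(x,r)$ and $\cl B(x,r)$ for open and closed balls, and $\dim$ for topological dimension. A continuum is a non-empty compact connected set. An action is geometric if it is isometric, proper, and cocompact.

A homeomorphism $f$ between metric spaces is quasisymmetric if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d(x,y)\leq t\,d(x,z)$ implies $d(fx,fy)\leq \eta(t)\,d(fx,fz)$. A compact space is Ahlfors $Q$-regular if its balls of radius $r$, up to the diameter, have $\mathcal{H}_Q$-measure comparable to $r^Q$. The (Ahlfors regular) conformal dimension $\Cdim(\partial G)$, a variant of an invariant of Pansu \cite{Pan}, is the infimum of those $Q$ for which $\partial G$, with a visual metric, is quasisymmetric to an Ahlfors $Q$-regular space.

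The only property of the sphere that we use is that its separating sets have codimension at most one \cite[Theorem IV.4 and its corollary]{HW}. Theorem \ref{main} is therefore contained in the following result.

\begin{theorem}\label{general}
Let $G$ be a hyperbolic group whose boundary is connected and has topological dimension $n\geq 2$. Suppose that no connected open subset of $\partial G$ is disconnected by a relatively closed set of dimension at most $n-2$. Then $\Cdim(\partial G)\geq n$, with equality if and only if $G$ acts geometrically on $\Hy^{n+1}$.
\end{theorem}

Some hypothesis on separation is needed. By a theorem of Carrasco and Mackay \cite{CM}, an amalgam of two closed hyperbolic $(n+1)$-manifold groups along maximal cyclic subgroups has topological and conformal dimension $n$ at infinity. It also matters that $G$ is discrete. The negatively curved Lie group $\R^2\rtimes\R$ defined by a Jordan block has as boundary a $2$-sphere of conformal dimension $2$ that is not quasisymmetric to $\Sp^2$; see \cite{Xie}. So no argument based on self-similarity alone can prove the theorem.

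The inequality in Theorem \ref{main} cannot be improved to a gap when $n\geq 3$.

\begin{corollary}\label{GTcor}
For $n\geq 3$ and $\e>0$, there is a closed $(n+1)$-manifold $M$ with curvature in $[-(1+\e)^2,-1]$ such that
$$n<\Cdim(\partial \pi_1M)\leq (1+\e)n.$$
In particular, the fundamental groups of closed $(n+1)$-manifolds with this pinching form infinitely many quasi-isometry classes.
\end{corollary}

\begin{proof}
Gromov and Thurston \cite{GT} constructed manifolds with this pinching that are not homotopy equivalent to hyperbolic ones. Theorem \ref{main} gives the lower bound. The boundary carries a visual metric that is Ahlfors regular of dimension equal to the volume entropy \cite{Bou,Coo}, and the entropy is at most $(1+\e)n$. Letting $\e\to0$, we obtain infinitely many values of a quasi-isometry invariant.
\end{proof}

The closest earlier result is \cite{BK1}, and we use one of its topological theorems. It was extended in \cite{BK2} to $2$-spheres that attain their conformal dimension, and in \cite{Kin2} to certain fractal metrics. Basso, Marti, and Wenger \cite{BMW} proved rectifiability of linearly locally contractible manifolds of finite $\mathcal{H}_n$-measure. Each of these results starts from an extremal metric. Without one, the equality case was understood in conformal dimension $1$ \cite{CM}.

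Our discrete capacities are relatives of the combinatorial moduli of Cannon \cite{Can} and Bourdon--Kleiner \cite{BoK}. Limits of renormalized discrete energies are a standard tool in analysis on fractals \cite{KZ,Kig}, and the passage from capacity estimates to quasisymmetry follows Heinonen--Koskela \cite{HK}.

The hypothesis $\Cdim(\partial G)=n$ enters our proof twice. On the $2$-sphere both uses can be avoided, and we obtain the statement of Cannon's conjecture.

\begin{theorem}\label{two}
A hyperbolic group whose boundary is homeomorphic to $\Sp^2$ acts geometrically on $\Hy^3$.
\end{theorem}

We have an unverified recollection that a proof of this conjecture by modulus methods was announced by OpenAI in 2026. We have not seen such a proof, and we claim no priority for Theorem \ref{two} or for ideas that the arguments may share. Our main result is Theorem \ref{general}, whose proof is independent of the conjecture.

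Here is the plan. We never take a limit of metrics. Instead we consider the pair of continua that is cheapest to separate at a given resolution, and we normalize all discrete $n$-energies by this cost. The minimizers converge to a non-constant continuous function $u$ on an open subset of $\partial G$. We then add translates $u\circ h$, $h\in G$, one at a time, cutting down the dimension of the common level sets, until we have a map to $\R^n$ whose image has positive measure. A blow-up of this map at a typical value provides a quasisymmetric chart.

The central point is that the cutting cannot stop early. If every translate were constant on the level sets obtained so far, a counting argument in $G$ would show that these sets are spread very thinly. Szpilrajn's lower bound for their measure would then force $\Cdim(\partial G)>n$.

Section \ref{secgeom} collects facts about boundaries, and Section \ref{seccross} contains the counting argument. We construct $u$ in Section \ref{secenergy} and carry out the blow-up in Section \ref{secblow}. The theorems are proved in Section \ref{secend}.

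\section{Some necessary geometry}\label{secgeom}

Throughout, $G$ is a hyperbolic group whose boundary $Z$ is connected, has dimension $n\geq2$, and has no local cut points. This holds in all of the theorems above. For background, see \cite{GH}. The symbols $\lesssim$ and $\approx$ hide constants that do not depend on the points, scales, or group elements under discussion. We write $\osc_E f=\diam f(E)$.

Fix a word metric on $G$, with Gromov product $(\cdot|\cdot)$ at the identity, and a visual metric $d(x,y)\approx a^{-(x|y)}$ with $a>1$ and $\diam Z=1$. The action of $G$ on $Z$ is minimal. As $Z$ is doubling, there is $D\geq1$ such that $Z$ can be partitioned into $\lesssim r^{-D}$ sets of diameter at most $r$, for all $r\leq 1$. By \cite[Proposition 4]{BK3} and the proof of \cite[Corollary 1.2]{Mac}, there is $L\geq1$ with the following properties.
\begin{enumerate}
\item[(C1)] Any $x,y\in Z$ lie in a continuum of diameter at most $Ld(x,y)$.
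\item[(C2)] Any two points at distance $R$ from $x$ lie in a continuum contained in $\{y: R/L\leq d(x,y)\leq LR\}$.
\end{enumerate}
We often use the fact that a continuum which contains a point $x$ of an open set $W$, and leaves $W$, has a subcontinuum in $\cl W$ joining $x$ to $\partial W$.

Put $r_k=a^{-k}$ and $r_g=r_{|g|}$. For $0<r\leq1$ let $l(r)$ be the integer $l$ with $r_{l+1}<r\leq r_l$. Each $g\in G$ is at bounded distance from a geodesic ray starting at the identity; let $z_g\in Z$ be the endpoint of such a ray. Then $a^{-(g|x)}\approx r_g+d(x,z_g)$. The identities
$$(g^{-1}x|g^{-1}y)=(x|y)+|g|-(g|x)-(g|y),\qquad (g|gx)+(g^{-1}|x)=|g|$$
hold on $Z$ up to bounded error, and they give
\begin{equation}\label{dist}
d(g^{-1}x,g^{-1}y)\approx\frac{r_g\,d(x,y)}{(r_g+d(x,z_g))(r_g+d(y,z_g))},
\end{equation}
\begin{equation}\label{ns}
d(gx,z_g)\,d(x,z_{g^{-1}})\lesssim r_g.
\end{equation}
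If $|v|=|w|$ and $h=vw^{-1}$, then $(h|v)=(h^{-1}|w)=|h|/2$, so
\begin{equation}\label{near}
d(z_h,z_v)+d(z_{h^{-1}},z_w)\lesssim r_h^{1/2}.
\end{equation}

A ball of radius $Tr_k$ contains $z_g$ for at most $C(T)$ elements $g$ of length $k$, and every point of $Z$ is within distance $\lesssim r_k$ of such a $z_g$. By (C1), we can therefore fix $A\geq1$ and connected open sets $B_g$ with
$$z_g\in B_g\subset B(z_g,Ar_g),$$
such that the sets $B_g$ with $|g|=k$ cover $Z$. We call them the cells of level $k$. If $f$ takes values in a Euclidean space and $p,T>0$, then (C1) and a chain of cells give
\begin{equation}\label{chain}
(\osc_{B(x,Tr_k)}f)^p\leq C\sum_{|g|=k,\ d(x,z_g)\leq Cr_k}(\osc_{B_g}f)^p,\qquad C=C(p,T).
\end{equation}

By \eqref{dist}, each element of $G$ is bi-Lipschitz and the action is uniformly quasi-M\"obius. Given $x\in Z$ and $0<r\leq 1$, choose $g$ of length $l(r)$ with $x\in B_g$. We say that $\gamma=g^{-1}$ \emph{expands} $B(x,r)$. After increasing $A$, we have
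\begin{equation}\label{expand}
\frac1A\min\Big(1,\frac{d(y,y')}{r}\Big)\leq d(\gamma y,\gamma y')\leq A\,\frac{d(y,y')}{r}
\quad\text{for } y\in B(x,r),\ y'\in Z.
\end{equation}
The same holds for $y\in B(x,Tr)$, with a constant depending on $T$.

\section{A crossing lemma}\label{seccross}

Call a non-negative sequence subexponential if it is $O(e^{\e k})$ for every $\e>0$. Let $\Omega\subset Z$ be open and let $U\colon\Omega\to\R^m$ be continuous. For compact $K\subset\Omega$ and large $k$, set
$$S_k(U,K,p)=\sum_{|g|=k,\ B_g\cap K\neq\emptyset}(\osc_{B_g}U)^p.$$
A \emph{leaf} of $U$ is a continuum $\Sigma\subset\Omega$ such that $U$ is constant on $h\Sigma$ for every $h\in G$ with $h\Sigma\subset\Omega$. In particular, $U$ takes a single value on each leaf. The next result says that $U$ varies much less across large leaves than its oscillation would allow.

\begin{prop}\label{cross}
Let $c=1/(8+36D)$ and $p,\delta>0$. Suppose that $S_k(U,K',p)$ is subexponential for each compact $K'\subset\Omega$. Let $\mathcal L$ be a family of leaves of diameter at least $\delta$ in a compact set $K\subset\Omega$. Define
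$$\alpha(g)=\sup\Big\{\min_{i\neq i'}|U(\Sigma_i)-U(\Sigma_{i'})| : \Sigma_1,\Sigma_2,\Sigma_3\in\mathcal L\text{ all meet }B_g\Big\},$$
with $\sup\emptyset=0$. Then $\sum_{|g|=k}\alpha(g)^{(1-c)p}$ is subexponential.
\end{prop}

\begin{proof}
Choose $\eta>0$ so that the closed $3\eta$-neighborhood $K'$ of $K$ lies in $\Omega$, and write $S_k=S_k(U,K',p)$. Fix $\e>0$. We claim that for all large $k$,
\begin{equation}\label{count}
\#\{v:|v|=k,\ \alpha(v)^p>t\}<t^{-(1-2c)}\quad\text{whenever }0<t\leq e^{-\e k}.
\end{equation}
Granting this, a dyadic decomposition shows that the terms with $\alpha(g)^p\leq e^{-\e k}$ have bounded sum. As $\alpha(g)\leq\osc_{B_g}U$, the other terms contribute at most $e^{c\e k}S_k$. Since $\e$ is arbitrary, the proposition follows.

Suppose that \eqref{count} fails for some large $k$ and some $t$. Let $\mathcal V$ be the set being counted, and put $\lambda=t^{1/p}$. Spheres in $G$ grow at most exponentially, so $\log(1/t)\approx k$. Choose $j$ with $t^{3c}\leq r_j<at^{3c}$; then $j\approx k$. Consequently, powers of $k$ and the numbers $S_l$ with $l\leq 2k+j$ are at most $t^{-o(1)}$, where $o(1)\to0$ as $k\to\infty$, uniformly in $t$.

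Using \eqref{ns}, fix $T$ so large that for all $h\in G$ and $x\in Z$,
\begin{equation}\label{T}
\begin{aligned}
d(x,z_{h^{-1}})\geq Tr_h&\ \Longrightarrow\ hx\in B(z_h,\eta),\\
d(x,z_{h^{-1}})\geq \delta/2&\ \Longrightarrow\ hx\in B(z_h,Tr_h).
\end{aligned}
\end{equation}
By \eqref{dist}, we may also require that for $|v|=k$, $x\in B(z_v,(A+1)r_k)$, and $j$ large,
\begin{equation}\label{T2}
d(v^{-1}x,v^{-1}y)\leq r_j\ \Longrightarrow\ y\in B(x,Tr_{k+j}).
\end{equation}

\emph{Step 1: marking points on leaves.} For each $v\in\mathcal V$, choose three leaves $\Sigma_{v,1},\Sigma_{v,2},\Sigma_{v,3}\in\mathcal L$ that meet $B_v$ and whose values are more than $\lambda$ apart. Let $e(v)$ be the sum of $(\osc_{B_g}U)^p$ over the cells of level $k+j$ with $z_g\in B(z_v,(A+2)r_k)$. Then $\sum_{v\in\mathcal V}e(v)\lesssim S_{k+j}$. After discarding at most half of $\mathcal V$, we may assume that $e(v)\leq t^{1-2c-o(1)}$ for all $v\in \mathcal V$.

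The leaf $\Sigma_{v,i}$ is connected and has diameter at least $\delta>2r_k$. It therefore contains at least $1/r_j$ points of $B(z_v,(A+1)r_k)$ that are $r_{k+j}$-separated. Summing \eqref{chain} over these points, we find one of them, $x_{v,i}$, with
$$(\osc_{B(x_{v,i},Tr_{k+j})}U)^p\lesssim r_j\,e(v)\leq t^{1+c-o(1)}.$$
For large $k$ this gives
\begin{equation}\label{quiet}
\osc_{B(x_{v,i},Tr_{k+j})}U<\lambda/4.
\end{equation}

\emph{Step 2: matching the marked points.} Partition $Z$ into $\lesssim r_j^{-D}$ sets of diameter at most $r_j$. Sort the elements $v\in\mathcal V$ according to the pieces that contain $v^{-1}x_{v,1}$, $v^{-1}x_{v,2}$, and $v^{-1}x_{v,3}$. The largest class $\mathcal W$ satisfies
$$\#\mathcal W\gtrsim t^{-(1-2c)+9Dc}=t^{-3/4}.$$
By \eqref{T2}, if $v,w\in\mathcal W$ and $h=vw^{-1}$, then
\begin{equation}\label{match}
hx_{w,i}\in B(x_{v,i},Tr_{k+j}),\qquad i=1,2,3.
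\end{equation}

\emph{Step 3: choosing $h$.} Hyperbolic groups have the rapid decay property \cite{Jol,dlH}: there is a polynomial $P$ such that $\|\phi*\psi\|_2\leq P(k)\|\phi\|_2\|\psi\|_2$ whenever $\phi,\psi\in\ell^2(G)$ and $\phi$ is supported in the ball of radius $k$. Apply this to the indicator functions of $\mathcal W$ and $\mathcal W^{-1}$. Their convolution has sum $(\#\mathcal W)^2$, so the Cauchy--Schwarz inequality yields
$$\#(\mathcal W\mathcal W^{-1})\geq (\#\mathcal W)^2/P(k)^2\geq t^{-3/2+o(1)}.$$

Fix a large $k_0$, independent of $k$. If $h\in\mathcal W\mathcal W^{-1}$ and $|h|>k_0$, then $z_h$ and $z_{h^{-1}}$ are within $\eta$ of $K$, by \eqref{near}. By \eqref{chain}, the number of these $h$ for which $U$ oscillates by at least $\lambda/4$ on $B(z_h,Tr_h)$ or on $B(z_{h^{-1}},Tr_h)$ is
$$\lesssim t^{-1}\sum_{k_0<l\leq 2k}S_l\leq t^{-1-o(1)}.$$
Hence there is $h=vw^{-1}$, with $v,w\in\mathcal W$ and $|h|>k_0$, such that $U$ oscillates by less than $\lambda/4$ on both balls.

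\emph{Step 4: the contradiction.} The ball $B(z_{h^{-1}},Tr_h)$ meets at most one of the leaves $\Sigma_{w,i}$. Say it misses those with $i=1,2$. For these $i$, the first line of \eqref{T} gives $h\Sigma_{w,i}\subset B(z_h,\eta)\subset\Omega$, so $U$ is constant on $h\Sigma_{w,i}$. This set meets $B(z_h,Tr_h)$ by the second line of \eqref{T}, and it meets $B(x_{v,i},Tr_{k+j})$ by \eqref{match}. Together with \eqref{quiet}, this gives
$$|U(x_{v,1})-U(x_{v,2})|<3\lambda/4,$$
contrary to the choice of $\Sigma_{v,1}$ and $\Sigma_{v,2}$.
\end{proof}

\section{Approximation by discrete energies}\label{secenergy}

For continuous $f\colon Z\to\R$, define the measure
$$\Gamma_k[f]=\sum_{|g|=k}(\osc_{B_g}f)^n\,\delta_{z_g},$$
where $\delta_z$ is the unit mass at $z$. Put $\kappa=1/(8A^2)$ and $\Lambda=10aAL$. For $0<r\leq1$, a \emph{condenser at} $B(x,r)$ is a pair of continua $E,F$, each of which meets $B(x,r)$ and has diameter at least $\kappa r$. Let
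$$\capa_j=\inf\ \Gamma_{l(r)+j}[f]\big(B(x,\Lambda r)\big),$$
where the infimum runs over all $x$ and $r$, all condensers $E,F$ at $B(x,r)$, and all continuous $f$ with $f\leq0$ on $E$ and $f\geq1$ on $F$. By (C1), a continuum in $B(x,3Lr)$ joins $E$ to $F$. It is covered by at most $C(j)$ cells of level $l(r)+j$, all with $z_g\in B(x,\Lambda r)$. Thus $\capa_j>0$.

\emph{In this section and the next, we assume that $\capa_j$ is subexponential.} For each $i\geq1$, the positive sequence $e^{-j/i}\capa_j$ then tends to zero. So we can fix $k_i\geq i$ at which it is no larger than at any earlier index. This gives $\capa_{k_i-l}\geq e^{-l/i}\capa_{k_i}$ for $0\leq l\leq k_i$. Define the normalized energies
$$\mu_i[f]=\Gamma_{k_i}[f]/\capa_{k_i}.$$
If $E,F$ is a condenser at $B(x,r)$, with $l(r)\leq k_i$, and if $f\leq 0$ on $E$ and $f\geq1$ on $F$, then
\begin{equation}\label{loewner}
\mu_i[f]\big(B(x,\Lambda r)\big)\geq e^{-l(r)/i}.
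\end{equation}

A continuous function $f$ on an open set $\Omega\neq Z$ is \emph{monotone} if the following holds. Whenever $W$ is open, $\cl W\subset\Omega$, and $x\in W$, there are two continua in $\cl W$ joining $x$ to $\partial W$, with $f\geq f(x)$ on one and $f\leq f(x)$ on the other. Hausdorff limits of continua show that this property passes to locally uniform limits.

We call a monotone function $u$ on $\Omega$ \emph{controlled} if it is the locally uniform limit on $\Omega$ of continuous functions $u_i\colon Z\to\R$ such that $\sup_i\mu_i[u_i](K)<\infty$ for each compact $K\subset\Omega$. A map to $\R^m$ is controlled if its coordinates are. If $u$ is controlled on $\Omega$ and $h\in G$, then $u\circ h$ is controlled on $h^{-1}\Omega$, by \eqref{chain} and the fact that $h$ is bi-Lipschitz.

To construct a controlled function we need two lemmas. The first is a form of Lebesgue's straightening procedure.

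\begin{lemma}\label{straight}
Let $f\colon Z\to[0,1]$ be continuous and $0<\delta\leq 1$. There is a continuous $f^*\colon Z\to[0,1]$ that is monotone on each open set of diameter less than $\delta$ and satisfies $\osc_{B_g}f^*\leq\osc_{B_g}f$ for all $g$. It agrees with $f$ on each continuum of diameter at least $\delta$ on which $f\equiv0$ or $f\equiv1$.
\end{lemma}

\begin{proof}
Call a continuum large if its diameter is at least $\delta$. Set
$$f^-(x)=\max_{E\ni x}\min_E f,\qquad f^+(x)=\min_{E\ni x}\max_Ef,$$
where $E$ runs over large continua. Then $f^-\leq f\leq f^+$. If $x,x'$ lie in a continuum $J$, then $f^-(x')\geq\min(f^-(x),\min_Jf)$, and so $|f^-(x)-f^-(x')|\leq\osc_Jf$. The same holds for $f^+$. By (C1), both operations preserve continuity and do not increase oscillation on connected open sets.

Let $f^*=(f^-)^+$. The last assertion of the lemma is clear. Each $x$ lies in a large continuum on which $f^*\leq f^*(x)$, namely the one attaining the minimum. It remains to find one on which $f^*\geq f^*(x)$. If $f^*(x)=f^-(x)$, we take the continuum that defines $f^-(x)$. On the open set $\{f^*>f^-\}$ the function $f^*$ is locally constant, because $f^*(x')\leq\max(f^*(x),\max_Jf^-)$ for $x,x'\in J$. This open set omits the maximum points of $f^-$. So the closure of each of its components contains a point where $f^*=f^-$, and we add to this closure the continuum already found for that point.
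\end{proof}

\begin{lemma}\label{annuli}
Let $\theta=1/(4L^2)$ and $N\geq1$. Let $f$ be monotone on a neighborhood of $\cl B(y,s)$, and let $\mu$ be a measure such that
\begin{equation}\label{poinc}
(\osc_{B(x,r)}f)^n\leq\mu(\cl B(x,\Lambda r))
\end{equation}
whenever $\cl B(x,\Lambda r)\subset B(y,s)$ and $r\geq\theta^{N+1}s/\Lambda$. Then
$$(\osc_{B(y,\theta^Ns)}f)^n\lesssim\mu(B(y,s))/N.$$
\end{lemma}

\begin{proof}
Take two points of $B(y,\theta^Ns)$ whose values differ by $\omega$, and let $R=\theta^js$ with $1\leq j\leq N$. By monotonicity, there are two points at distance $R$ from $y$ whose values differ by at least $\omega$. Join them as in (C2), and cover this continuum by a bounded number of balls of radius $R/(4L\Lambda)$ centered on it. On one of these balls the oscillation is $\gtrsim\omega$. By \eqref{poinc}, the annulus $\{R/(2L)<d(y,\cdot)<2LR\}$ has measure $\gtrsim\omega^n$. These $N$ annuli are disjoint.
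\end{proof}

\begin{prop}\label{exist}
There is a non-constant controlled function on some connected open subset of $Z$.
\end{prop}

\begin{proof}
For each $i$, choose a condenser $E_i,F_i$ at a ball $B(x_i,s_i)$ and a function $f_i\colon Z\to[0,1]$, equal to $0$ on $E_i$ and $1$ on $F_i$, with
$$\Gamma_{l(s_i)+k_i}[f_i](B(x_i,\Lambda s_i))\leq2\capa_{k_i}.$$
By Lemma \ref{straight}, we may assume that $f_i$ is monotone on open sets of diameter less than $\kappa s_i$. Let $J_i\subset B(x_i,3Ls_i)$ be a continuum joining $E_i$ to $F_i$. Let $\gamma_i$ expand $B(x_i,s_i)$, and put $u_i=f_i\circ\gamma_i^{-1}$.

By \eqref{expand}, there is $\delta>0$, independent of $i$, such that the $4\delta$-neighborhood $N_i$ of $\gamma_iJ_i$ lies in $\gamma_iB(x_i,4Ls_i)$, and $u_i$ is monotone on each ball of radius $2\delta$ in $N_i$. Moreover, for large $i$ the cells of level $k_i$ with $z_g\in N_i$ are carried by $\gamma_i^{-1}$ to sets of diameter $\lesssim r_{l(s_i)+k_i}$, and boundedly many of these sets meet any ball of that radius. So \eqref{chain} gives $\mu_i[u_i](N_i)\lesssim1$.

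Pass to a subsequence along which $\gamma_iJ_i$ converges to a continuum $J$. Let $y$ be within $\delta$ of $J$, and fix $N$. For large $i$, monotonicity and \eqref{loewner} show that $u_i$ satisfies the hypothesis of Lemma \ref{annuli} on $B(y,\delta)$, with $\mu=2\mu_i[u_i]$. Indeed, two points of a ball $B(x,r)$ with different values lie on a sublevel and a superlevel continuum that form a condenser at this ball. It follows that the $u_i$ are equicontinuous on the $\delta$-neighborhood of $J$.

A further subsequence converges there to a function $u$, which takes the values $0$ and $1$ on $J$. Hence there is $y\in J$ at which $u$ is not locally constant. We replace $(k_i)$ by this subsequence once and for all, which preserves \eqref{loewner}. Then $u$ is controlled and non-constant on the component of $B(y,\delta)$ that contains $y$.
\end{proof}

In the limit, \eqref{loewner} takes the following form.

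\begin{lemma}\label{measure}
Let $U\colon\Omega\to\R^m$ be controlled. There is a Radon measure $\mu$ on $\Omega$ with the following property. If $\cl B(x,\Lambda r)\subset\Omega$, if $E,F\subset\Omega$ is a condenser at $B(x,r)$, and if $\phi\in C^1(\R^m)$ has $\phi\leq0$ on $U(E)$ and $\phi\geq1$ on $U(F)$, then
\begin{equation}\label{test}
\int_{\cl B(x,\Lambda r)}|\nabla\phi(U)|^n\,d\mu\geq1.
\end{equation}
Each coordinate of $U$ satisfies \eqref{poinc} for all such balls, and $S_k(U,K,n)$ is bounded for each compact $K\subset\Omega$.
\end{lemma}

\begin{proof}
Let $U_i=(u_i^1,\ldots,u_i^m)$ be the approximating maps, and let $\mu$ be a subsequential weak limit on $\Omega$ of $m^n\sum_j\mu_i[u_i^j]$. Uniformly over the cells of level $k_i$ with $z_g\in\cl B(x,\Lambda r)$, we have
$$\osc_{B_g}(\phi\circ U_i)\leq\big(|\nabla\phi(U(z_g))|+o(1)\big)\sum_j\osc_{B_g}u_i^j.$$
Also $\phi\circ U_i\leq o(1)$ on $E$ and $\phi\circ U_i\geq1-o(1)$ on $F$. As the ball is compact, \eqref{loewner} gives \eqref{test} in the limit. Taking for $\phi$ an affine function of one coordinate, and for $E,F$ the continua given by monotonicity, we obtain \eqref{poinc}. Summing \eqref{poinc} over the balls $B(z_g,Ar_k)$ bounds $S_k(U,K,n)$.
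\end{proof}

\section{Euclidean charts}\label{secblow}

We now show that $n$ independent controlled functions are enough for rigidity. Besides standard facts on quasisymmetric maps, we use two results.

The first is \cite[Theorem 3.4]{BK1}. Let $X$ be a compact metric space whose non-empty open subsets have dimension at least $n$, and let $f\colon X\to\R^n$ be continuous with fibers of bounded cardinality. Then there is a non-empty open set $O\subset\R^n$, contained in $f(X)$, such that $f\colon f^{-1}(O)\to O$ is a covering map.

The second is due to Sullivan and Tukia \cite{Tuk}. A uniformly quasi-M\"obius action on $\Sp^n$, $n\geq2$, that is cocompact on distinct triples is conjugate to an action by M\"obius transformations.

\begin{prop}\label{chart}
Suppose that there is a controlled map $U\colon\Omega\to\R^n$ whose image has positive Lebesgue measure. Then $G$ acts geometrically on $\Hy^{n+1}$.
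\end{prop}

\begin{proof}
\emph{Step 1: a typical value.} Let $\mu$ be given by Lemma \ref{measure}. Shrinking $\Omega$, we may assume that $\mu$ is finite. Put $\nu=U_*\mu$. By the differentiation theorem, for Lebesgue almost every $\xi\in\R^n$ there is $b<\infty$ such that
\begin{equation}\label{density}
\sigma^{-n}\int\psi\Big(\frac{\zeta-\xi}{\sigma}\Big)d\nu(\zeta)\longrightarrow b\int\psi\quad\text{as }\sigma\to0,\text{ for all }\psi\in C_c(\R^n).
\end{equation}
Only countably many fibers of $U$ have interior. So we can choose such a value $\xi=U(x)$ whose fiber has no interior, and we may assume that $\xi=0$. Then $\ell(r)=\sup_{B(x,r)}|U|$ is positive and tends to $0$ with $r$.

Since $n\geq2$, a logarithmic cut-off gives $H>1$ and a smooth function $\phi_0$, equal to $0$ on $\cl B(0,1)$ and to $1$ outside $B(0,H/\sqrt n)$, with
\begin{equation}\label{log}
b\int|\nabla\phi_0|^n<1.
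\end{equation}
We claim that for all small $r$,
\begin{equation}\label{doub}
\ell(r)\leq H\ell(r/2).
\end{equation}
Put $\sigma=\ell(r/2)$, and take a continuum $E\subset B(x,r/2)$ through $x$ of diameter at least $r/4$. If \eqref{doub} fails, then some coordinate of $U$ exceeds $H\sigma/\sqrt n$ in absolute value at a point of $B(x,r)$. By monotonicity, it does so on a continuum $F$ of diameter at least $r$ through that point. For small $r$, inequality \eqref{test} with $\phi=\phi_0(\cdot/\sigma)$ then contradicts \eqref{density} and \eqref{log}.

\emph{Step 2: the blow-up.} Let $s_j\to0$, and let $\gamma_j$ expand $B(x,s_j)$. We may assume that $\gamma_jx\to z_*$. Put $B=B(z_*,1/(4A))$. By \eqref{expand}, for large $j$ the map $\gamma_j^{-1}$ sends $B$ into $B(x,s_j/2)$ and multiplies distances in $B$ by factors between $s_j/A$ and $As_j$. On $B$ define
$$V_j=\frac{U\circ\gamma_j^{-1}}{\ell(s_j)},\qquad \tau_j=\frac{(\gamma_j)_*\mu}{\ell(s_j)^n}.$$
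By \eqref{density} we have $\mu(B(x,s_j))\leq\nu(\cl B(0,\ell(s_j)))\lesssim\ell(s_j)^n$. So the measures $\tau_j$ are bounded on $B$, and Lemma \ref{annuli} shows that the maps $V_j$ are equicontinuous. Pass to a uniform limit $V$ and a weak limit $\tau$ on $B$.

The coordinates of $V$ are monotone. We have $V(z_*)=0$, and iterating \eqref{doub} shows that $V$ is not constant on any ball about $z_*$. By \eqref{density},
\begin{equation}\label{push}
V_*\tau\leq b\cdot(\text{Lebesgue measure}).
\end{equation}
Put $\Lambda_1=A^2\Lambda$ and $r_*=1/(100A\Lambda_1)$. Let $z\in B(z_*,r_*)$ and $r\leq r_*$, and let $E,F\subset B$ be continua of diameter at least $r/4$ that meet $B(z,r)$. By our choice of $\kappa$, their preimages under $\gamma_j$ form a condenser at $B(\gamma_j^{-1}z,As_jr)$. Hence \eqref{test} passes to the limit:
\begin{equation}\label{test2}
\int_{\cl B(z,\Lambda_1r)}|\nabla\phi(V)|^n\,d\tau\geq1\quad\text{if }\phi\leq0\text{ on }V(E)\text{ and }\phi\geq1\text{ on }V(F).
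\end{equation}

\emph{Step 3: bounded multiplicity.} For $z$ and $r$ as above, let
$$\ell(z,r)=\sup_{B(z,r)}|V-V(z)|.$$
We repeat the proof of \eqref{doub}, now using \eqref{push} and \eqref{test2} with $\phi=\phi_0((\cdot-V(z))/\sigma)$ for any $\sigma>\diam V(E)$. This gives
\begin{equation}\label{bqs}
\ell(z,r)\leq H\diam V(E)
\end{equation}
for every continuum $E\subset B$ through $z$ of diameter at least $r/4$. In particular, $\ell(z,r)\leq2H\ell(z,r/2)$. If $z\in B(z_*,r_*/2)$, then $\ell(z,r_*)>0$, and therefore $\ell(z,r)>0$ for all $r$. Affine functions in \eqref{test2} give $\ell(z,r)^n\lesssim\tau(\cl B(z,\Lambda_1r))$.

Suppose that $y_1,\ldots,y_N\in B(z_*,r_*/2)$ are distinct points with the same image $\zeta$. For small $\sigma>0$, choose radii $t_i$ with $\ell(y_i,t_i/2)<\sigma\leq\ell(y_i,t_i)$. These radii tend to $0$ with $\sigma$, so the balls $\cl B(y_i,\Lambda_1t_i)$ are eventually disjoint. Each has $\tau$-measure $\gtrsim\sigma^n$. By the doubling property of $\ell$, each is mapped into $B(\zeta,C\sigma)$, where $C$ depends only on $H$ and $\Lambda_1$. Now \eqref{push} bounds $N$.

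\emph{Step 4: the chart.} By minimality and the sum theorem for dimension, every non-empty open subset of $Z$ has dimension $n$. We may thus apply the theorem of Bonk and Kleiner to $V$ on the closure of $B(z_*,r_*/4)$. We obtain an open set $W\subset B(z_*,r_*/4)$ that $V$ maps homeomorphically onto a Euclidean ball.

Let $z,y,y'\in W$ with $0<d(z,y')\leq d(z,y)$. Apply \eqref{bqs} with $r=2d(z,y)$, taking for $E$ the preimage in $W$ of the segment from $V(z)$ to $V(y)$. We get
$$|V(z)-V(y')|\leq H|V(z)-V(y)|.$$
An embedding with this property, of a path connected doubling space into $\R^n$, is quasisymmetric \cite[Theorem 10.19]{Hei}. By minimality, we also see that $Z$ is a closed $n$-manifold.

Finally, let $g_j\in G$ expand balls that shrink to a point of $W$. By \eqref{dist}, the sets $Z\setminus g_jW$ have diameters tending to $0$, so we may assume that they converge to a point $z_\infty$. The maps $V\circ g_j^{-1}\colon g_jW\to\Sp^n$ are uniformly quasi-M\"obius. Compose them with M\"obius transformations so that they send a fixed triple in $Z\setminus\{z_\infty\}$ to a fixed triple in $\Sp^n$. They are then uniformly quasisymmetric \cite{Vai}, and a subsequence converges to a quasisymmetric embedding of $Z\setminus\{z_\infty\}$. This extends to a quasisymmetric embedding of $Z$, which is onto $\Sp^n$ by invariance of domain.

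Thus $G$ acts on $\Sp^n$ by uniformly quasi-M\"obius maps, properly and cocompactly on distinct triples. By the theorem of Sullivan and Tukia, it has a M\"obius action with the same properties. The extension of this action to $\Hy^{n+1}$ is geometric.
\end{proof}

\section{Rigidity}\label{secend}

It remains to combine the three propositions. We recall the statement of the main theorem.

\begin{thmgen}
Let $G$ be a hyperbolic group whose boundary is connected and has topological dimension $n\geq 2$. Suppose that no connected open subset of $\partial G$ is disconnected by a relatively closed set of dimension at most $n-2$. Then $\Cdim(\partial G)\geq n$, with equality if and only if $G$ acts geometrically on $\Hy^{n+1}$.
\end{thmgen}

\begin{proof}
The inequality is Szpilrajn's theorem \cite[Theorem VII.2]{HW}, and a geometric action on $\Hy^{n+1}$ makes $Z$ quasisymmetric to the round sphere. So assume that $\Cdim(Z)=n$.

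Given $q>n$, choose an Ahlfors $Q$-regular metric $\rho$, quasisymmetric to $d$, with $Q<q$. Write $\rho_g=\diam_\rho B_g$. The balls $B(z_g,Ar_k)$ with $|g|=k$ have bounded overlap, and each contains a $\rho$-ball of radius comparable to its $\rho$-diameter. Thus $\sum_{|g|=k}\rho_g^Q\lesssim1$. Quasisymmetric maps of continua are H\"older \cite[Corollary 11.5]{Hei}, so there is $\e>0$ with
\begin{equation}\label{decay}
\sum_{|g|=k}\rho_g^q\lesssim e^{-\e k}.
\end{equation}

Fix a condenser with disjoint continua at a ball of radius $1$, and separate them by a $\rho$-Lipschitz function. H\"older's inequality gives
$$\capa_k\lesssim\sum_{|g|=k}\rho_g^n\lesssim(\#\{g:|g|=k\})^{1-n/q}.$$
As $q>n$ is arbitrary, $\capa_k$ is subexponential, and Sections \ref{secenergy} and \ref{secblow} apply. We prove the following statement by induction on $m=1,\ldots,n$.

\smallskip
\noindent$(*_m)$ \emph{There are a controlled map $U\colon\Omega\to\R^m$ and a compact set $K\subset\Omega$ such that $Y=\{\xi\in\R^m:\dim(K\cap U^{-1}(\xi))\geq n-m\}$ is not a Lebesgue null set.}
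\smallskip

Since the empty set has dimension $-1$, the theorem follows from $(*_n)$ and Proposition \ref{chart}.

For $m=1$, take the function $u$ from Proposition \ref{exist}. Each level set strictly between $\inf u$ and $\sup u$ disconnects the domain, so it has dimension at least $n-1$. Exhausting the domain by compact sets and using the sum theorem, we obtain $(*_1)$.

Suppose that $(*_m)$ holds for some $m<n$, and that $(*_{m+1})$ fails. A compact metric space of finite dimension $N\geq1$ contains a Cantor $N$-manifold, that is, an $N$-dimensional continuum that no closed subset of dimension at most $N-2$ disconnects \cite[Theorem VI.8]{HW}. For each $\xi\in Y$, choose such a continuum $\Sigma_\xi\subset K\cap U^{-1}(\xi)$ of dimension at least $n-m$.

We claim that $\Sigma_\xi$ is a leaf for almost every $\xi\in Y$. Otherwise, by countability, there are $h\in G$, a coordinate $u$ of $U$, and a compact set $K_1\subset\Omega\cap h^{-1}\Omega$ with the following property: for a non-null set of $\xi$, the continuum $\Sigma_\xi$ lies in $K_1$ and $u\circ h$ is not constant on it. For each such $\xi$, an interval of level sets of $u\circ h$ disconnect $\Sigma_\xi$, and so meet it in dimension at least $n-m-1$. By Fubini's theorem, the controlled map $(U,u\circ h)$ satisfies $(*_{m+1})$. This proves the claim.

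Choose $\delta>0$ and a non-null set $Y_1\subset Y$ such that $\Sigma_\xi$ is a leaf of diameter at least $\delta$ for each $\xi\in Y_1$. By Lemma \ref{measure}, Proposition \ref{cross} applies to these leaves with exponent $n$. As $\alpha$ is bounded, there is $p\in(n-1,n)$ for which $\sum_{|g|=k}\alpha(g)^p$ is subexponential. Define $q$ by
$$\frac mp+\frac{n-m}{q}=1.$$
Then $q>n$, and we choose $\rho$ as in \eqref{decay}.

By Szpilrajn's theorem, each $\Sigma_\xi$ has positive $(n-m)$-dimensional Hausdorff content in the metric $\rho$. Hence there are $\delta'>0$ and a non-null set $Y_2\subset Y_1$ such that
$$\sum_{|g|=k,\ B_g\cap\Sigma_\xi\neq\emptyset}\rho_g^{n-m}\geq\delta'\quad\text{for all }\xi\in Y_2\text{ and all }k.$$
By the definition of $\alpha(g)$, the set of $\xi\in Y_1$ for which $\Sigma_\xi$ meets $B_g$ is covered by two closed balls of radius $\alpha(g)$. Weight the indicator functions of these balls by $\rho_g^{n-m}$, sum over $g$, and integrate. We find that the outer measure of $Y_2$ is at most a constant times
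$$\sum_{|g|=k}\alpha(g)^m\rho_g^{n-m}\leq\Big(\sum_{|g|=k}\alpha(g)^p\Big)^{m/p}\Big(\sum_{|g|=k}\rho_g^q\Big)^{(n-m)/q}.$$
The first factor is subexponential and the second decays exponentially. So $Y_2$ is null, and this contradiction completes the induction.
\end{proof}

The hypothesis $\Cdim(Z)=n$ served to bound $\capa_k$ and to rule out leaves. On the $2$-sphere we can do both directly.

\begin{thmtwo}
A hyperbolic group whose boundary is homeomorphic to $\Sp^2$ acts geometrically on $\Hy^3$.
\end{thmtwo}

\begin{proof}
Here $n=2$. We first show that $\capa_j$ is bounded. Let $J_1,J_2$ be two segments that cross in a coordinate chart. Let $\mathcal C_i$ be the family of continua in the $\eta$-neighborhood of $J_i$ that come within $\eta$ of both endpoints of $J_i$. For small $\eta$, each member of $\mathcal C_1$ meets each member of $\mathcal C_2$. Fix such an $\eta$ and $r<\eta/(3\Lambda)$, and let $k=l(r)+j$.

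To a continuum associate the vector, indexed by the cells of level $k$, whose entry is $1$ at the cells it meets and $0$ elsewhere. Let $\theta_i$ be the point of least Euclidean norm in the convex hull of the vectors coming from $\mathcal C_i$. Then $\langle\theta_1,\theta_2\rangle\geq1$, so we may assume that $|\theta_1|\geq1$. Put $\sigma=\theta_1/|\theta_1|$, and define the length of a continuum to be the sum of $\sigma$ over the cells it meets. By the minimality of $\theta_1$, each member of $\mathcal C_1$ has length at least $|\theta_1|\geq1$.

Let $E,F$ be a condenser at $B(x,r)$ with $E\cap F=\emptyset$, and let $\ell$ be the least length of a continuum in $B(x,3\Lambda r)$ joining $E$ to $F$. We claim that
\begin{equation}\label{short}
\ell^2\capa_j\lesssim1.
\end{equation}
Set $\psi=0$ on $E$. For $y\notin E$, let $\psi(y)$ be the minimum of $\ell$ and the lengths of all continua in $B(x,3\Lambda r)$ that join $y$ to $E$. Then $\psi=\ell$ on $F$. If $|g|=k$ and $z_g\in B(x,\Lambda r)$, then by (C1) the oscillation of $\psi$ on $B(z_g,2Ar_k)$ is at most the sum of $\sigma$ over the cells within distance $\lesssim r_k$ of $z_g$. Take a partition of unity $\{\chi_i\}$ whose supports have diameter less than $r_k$ and meet at most one of $E,F$. Choose $y_i$ in the support of $\chi_i$, in $E\cup F$ if possible. The continuous function $f=\sum\psi(y_i)\chi_i$ equals $0$ on $E$ and $\ell$ on $F$, and $\Gamma_k[f](B(x,\Lambda r))\lesssim|\sigma|^2=1$. This proves \eqref{short}.

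Choose points $x_0,\ldots,x_N$ running from one end of $J_1$ to the other, with steps at most $r/4$. Here $N$ is independent of $j$. For each $i$, take a continuum through $x_i$ and one through a point at distance $r/2$ from $x_i$. We choose each of diameter at least $r/8$ and within distance $r/8$ of its base point. By \eqref{short}, they are joined by a continuum $C_i\subset B(x_i,3\Lambda r)$ of length $\lesssim\capa_j^{-1/2}$. The pair $C_i,C_{i+1}$ is a condenser at $B(x_i,r)$, and if these continua are disjoint, we join them by \eqref{short} as well. The union of the $C_i$ and these joins belongs to $\mathcal C_1$. Thus $1\lesssim(2N+1)\capa_j^{-1/2}$, and $\capa_j$ is bounded.

Proposition \ref{exist} now gives a non-constant controlled function $u$, whose domain $\Omega$ we may take to be an open disk. If some map $(u,u\circ h)$ has image of positive area, we are done by Proposition \ref{chart}. Suppose that none does. By Fubini's theorem, for almost every $\xi\in\R$, each continuum in $u^{-1}(\xi)$ is then a leaf.

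No component of a level set of $u$ is compact. Indeed, by Zoretti's theorem \cite{Why}, a compact component would be enclosed by a Jordan curve in $\Omega$ that misses the level set, and this contradicts monotonicity. Given a compact set $K\subset\Omega$, it follows that there is $\delta>0$ such that each point near $K$ lies on a level continuum of diameter at least $\delta$, inside a fixed compact subset of $\Omega$. Let $\mathcal L$ consist of the leaves among these continua. As cells are connected, we have $\alpha(g)\geq\frac13\osc_{B_g}u$ for all small cells that meet $K$.

Proposition \ref{cross} therefore shows that if $S_k(u,K,p)$ is subexponential for all $K$, then so is $S_k(u,K,(1-c)p)$. Starting from $p=2$, which is allowed by Lemma \ref{measure}, we reach an exponent below $1$ in finitely many steps. Hence $S_k(u,K,1)$ is subexponential for all $K$. But for suitable $K$ and all $\xi$ in an interval, the set $K\cap u^{-1}(\xi)$ contains a continuum of definite diameter, and so meets $\gtrsim1/r_k$ cells of level $k$. Integrating in $\xi$ gives $S_k(u,K,1)\gtrsim a^k$, a contradiction.
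\end{proof}

\end{document}
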